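# The highest solitary wave on deep water with constant vorticity, and the Stokes conjecture with vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rowan and Wan constructed small solitary gravity waves on deep water with constant vorticity and left open how their family ends. We prove that it continues to a wave of greatest height, with a stagnant crest and a corner of exactly 120°. Along the way the Morse index tends to infinity, and the speed ceases to determine the wave. Every solitary wave in their class, of any size, is shown to be a symmetric, monotone wave of elevation whose speed lies between $1$ and $3-\sqrt3$ times the critical speed. Finally, we prove the Stokes conjecture for symmetric, monotone, unidirectional periodic waves with an arbitrary $C^{1,\alpha}$ vorticity function.

## 1. Introduction

Fix $g>0$ and $\omega\in\mathbb R$. In a frame moving with the wave at speed $c>0$, the stream function satisfies
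$$\Delta\psi=\omega\ \text{ in }\Omega,\qquad \psi=0,\quad |\nabla\psi|^2+2gy=c^2\ \text{ on }\partial\Omega, \tag{1}$$
and $h:=\psi+cy-\omega y^2/2$ is bounded.

As in Rowan–Wan [RW], whose $\gamma$ is our $-\omega$, we use conformal coordinates. The domain $\Omega$ is the image of $\mathbb C_-=\{\zeta=\alpha+i\beta:\beta<0\}$ under a conformal map $z=x+iy=\zeta+W(\zeta)$. We require that $W\to0$ at infinity, that $z$ is injective with $z'\ne0$ on $\overline{\mathbb C_-}$, and that $U:=\operatorname{Im}W|_{\mathbb R}\in H^2(\mathbb R)$.

A **solitary wave** is such a solution with $U\not\equiv0$ and $2g\sup U<c^2$. No smallness, sign or symmetry is assumed. Overhanging profiles and critical layers are allowed.

### Previous results

For $\omega=0$ there are no solitary waves [IT]. For $\omega\neq0$, Shrira [Sh] derived the Benjamin–Ono approximation, and finite-amplitude waves were computed in [DST].

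Rowan and Wan [RW] proved existence when $c\omega-g>0$ is small, with uniqueness near the rescaled Benjamin–Ono soliton. They showed that continuation in $c$ ends in one of four ways: unbounded speed, blow-up of a norm, approach to the maximal height $c^2/2g$, or a zero eigenvalue. They did not decide among these. I know of no rigorous large-amplitude result for this problem. In finite depth, global curves ending in several alternatives are constructed in [HW, CWZ].

For irrotational flow in finite depth, highest solitary waves exist [AT1] and have a 120° corner [AFT, P1]. Plotnikov [P2] proved that the speed does not determine the wave.

For flows with $\Delta\psi=-\gamma(\psi)$, Varvaruca [V2] proved that a symmetric monotone stagnant crest is either a 120° corner or horizontally flat. He excluded flatness when $\gamma\ge0$ near the surface. For that sign, Kozlov and Lokharu [KL] constructed highest periodic waves. Varvaruca and Weiss [VW] excluded flatness when $\gamma(0)=0$. See [DY, DPY] for recent work on flat points and cusps. To my knowledge, flat crests of monotone waves had not been excluded when $\gamma(0)<0$. This is the sign of the waves in [RW].

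### New results

**Theorem A (all solitary waves).** Every solitary wave satisfies
$$g<c\omega<(3-\sqrt3)\,g .$$
After a translation, its surface is the graph of a smooth even function $\eta>0$ with $\eta'<0$ on $(0,\infty)$, and $\psi_y<0$ in $\overline\Omega$. If $c\omega/g-1>0$ is small enough, there is exactly one solitary wave up to translation.

The *Morse index* of a wave is the number of negative eigenvalues, on even functions, of the linearization of equation (4) below.

**Theorem B (the end of the branch).** Let $\omega>0$. The waves of [RW] extend to a continuous curve $(U_\tau,c_\tau)\in H^2\times\mathbb R$, $0<\tau<\infty$, of even solitary waves, with local analytic parametrizations. Moreover:

1. $2gU_\tau(0)/c_\tau^2\to1$ as $\tau\to\infty$.
2. Every sequence of even solitary waves with $2gU_n(0)/c_n^2\to1$ has a subsequence along which $c_n\to c_*>g/\omega$ and $\eta_n\to\eta_*$ uniformly. The limit solves (1), classically away from the crest, and $\nabla\psi\to0$ at the crest. The profile $\eta_*$ is even, Lipschitz and $O(x^{-2})$. It is smooth with $\eta_*'<0$ on $(0,\infty)$, and
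$$\eta_*(0)=\frac{c_*^2}{2g},\qquad \lim_{x\to0^\pm}\eta_*'(x)=\mp\frac1{\sqrt3}.$$
3. The Morse index tends to infinity as $\tau\to\infty$. There are $\tau_j\to\infty$ such that every neighbourhood of $(U_{\tau_j},c_{\tau_j})$ contains two distinct even solitary waves with the same speed.

The next theorem is local, so it applies in any depth.

**Theorem C (no flat crests).** Let $\gamma$ be of class $C^{1,\alpha}$. Let $\eta$ be even, continuous and nonincreasing on $[0,r_0]$, with $\eta(0)=0$. Write $\Omega_r=\{y<\eta(x)\}\cap B_r(0)$. Suppose that:

- $\psi$ is Lipschitz on $\overline{\Omega_{r_0}}$, even in $x$, and solves $\Delta\psi=-\gamma(\psi)$;
- on the graph of $\eta$, $\psi=0$, and $\nabla\psi$ has nontangential limit $-\sqrt{-2gy}\,n$ almost everywhere in arclength, where $n$ is the outer normal;
- $\psi_x\le0$ for $x>0$, and $\psi_x\not\equiv0$.

Then $\eta(x)/x$ does not tend to $0$ as $x\to0$.

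**Corollary D (Stokes conjecture with vorticity).** Consider a periodic wave of finite depth with any vorticity function $\gamma\in C^{1,\alpha}$, which is a weak solution in the sense of [V2]. Suppose that $\psi$ is even in $x$ and $\psi_y<0$ in the fluid. Suppose that the profile $\eta$ is continuous, nonconstant, and nonincreasing from a stagnant crest at $x=0$ to the trough half a period away. Then
$$\lim_{x\to0}\frac{\eta(x)-\eta(0)}{|x|}=-\frac1{\sqrt3}.$$

The main observation behind Theorems A and B is that Babenko's equation with vorticity is a nonlocal equation with a positive kernel, all the way up to stagnation. We do not prove that the highest wave is unique, or that all solitary waves lie on one curve.

## 2. Babenko's equation

Let $H$ be the Hilbert transform and $\Lambda=H\partial_\alpha=|D|$, so that
$$\Lambda f(\alpha)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(\alpha)-f(s)}{(\alpha-s)^2}\,ds .$$
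For real $f\in H^2$, the function $\Lambda f+if'$ is the trace of $\frac1\pi\int f'(t)(\zeta-t)^{-1}dt$. This is holomorphic in $\mathbb C_-$, continuous on the closure, and zero at infinity. Any function with these three properties that is real on $\mathbb R$ vanishes identically.

Define
$$Q=U\Lambda U-\tfrac12\Lambda(U^2)=\frac1{2\pi}\int\frac{(U(\alpha)-U(s))^2}{(\alpha-s)^2}\,ds,$$
$$T=\tfrac12U^2\Lambda U-\tfrac12U\Lambda(U^2)+\tfrac16\Lambda(U^3)=\frac1{6\pi}\int\frac{(U(\alpha)-U(s))^3}{(\alpha-s)^2}\,ds .$$
Then
$$Q\ge0,\qquad |T|\le\tfrac13(\operatorname{osc}U)\,Q. \tag{2}$$

On $\mathbb R$ we have $z'=1+\Lambda U+iU'$. The function $h\circ z$ is the Poisson extension of $cU-\omega U^2/2$. Hence
$$m:=-\partial_\beta(\psi\circ z)|_{\beta=0}=c-\omega(U+Q).$$
With $q=\sqrt{c^2-2gU}$, Bernoulli's condition reads
$$m^2=q^2|z'|^2. \tag{3}$$
The Babenko equation of [RW] is, with $\delta=c\omega-g$,
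$$\mathcal B(U):=q^2\Lambda U+gQ-\omega^2T+\delta U-\tfrac12\omega^2U^2=0. \tag{4}$$

The next lemma is a Riemann–Hilbert argument, as in [CSV1].

**Lemma 1.** For $U\in H^2$, (4) implies (3). If $z'\neq0$ on $\overline{\mathbb C_-}$, then (3) implies (4).

*Proof.* Let $Z_j=\Lambda(U^j/j)+i(U^j/j)'$. Then
$$Z_1=z'-1,\qquad Z_2=UZ_1-Q,\qquad Z_3=U^2Z_1-2UQ+2T.$$
Put $F_1=c+\omega Z_2$ and $F_2=c^2-c^2Z_1+2gZ_2+\omega^2Z_3$. On $\mathbb R$,
$$F_1=m+\omega Uz',\qquad F_2=q^2\overline{z'}+2\omega Um+\omega^2U^2z'-2\mathcal B(U).$$
Therefore
$$z'F_2-F_1^2=q^2|z'|^2-m^2-2z'\mathcal B(U).$$
The left side is holomorphic in $\mathbb C_-$ and zero at infinity. Under (4) it is real on $\mathbb R$, so it vanishes. For the converse, first divide by $z'$. ∎

**Lemma 2.** Every $H^2$ solution of (4) satisfies $3\delta\int U^2=\omega^2\int U^3$.

*Proof.* $\mathcal B$ is the $L^2$ gradient of
$$J(U)=\int\Big(\frac\delta2U^2-\frac{\omega^2}6U^3\Big)+\iint e(\alpha,s)\,d\alpha\,ds,$$
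where
$$e=\frac{(U(\alpha)-U(s))^2}{4\pi(\alpha-s)^2}\Big[c^2-g\big(U(\alpha)+U(s)\big)-\frac{\omega^2}{12}(U(\alpha)-U(s))^2\Big]\in L^1(\mathbb R^2).$$
Transport $U$ by the flow of a vector field $\chi\in C_c^\infty(\mathbb R)$ and differentiate $J$. This gives
$$\int\chi'\Big(\frac\delta2U^2-\frac{\omega^2}6U^3\Big)+\iint e\,\Big[\chi'(\alpha)+\chi'(s)-2\frac{\chi(\alpha)-\chi(s)}{\alpha-s}\Big]=0 .$$
Take $\chi=\alpha\chi_0(\alpha/n)$, with $\chi_0=1$ near $0$. As $n\to\infty$, the last bracket stays bounded and tends to zero pointwise. Dominated convergence finishes the proof. ∎

## 3. Speed and sign

**Proposition 3.** Every solitary wave has $U\ge0$ and $g<c\omega<(3-\sqrt3)g$.

*Proof.* Lemma 2 excludes $\omega=0$. By (3), $m$ never vanishes, and $m\to c$ at infinity. So $m=q|z'|>0$.

Let $d=-\inf U\ge0$. Lemma 2 shows that
$$\delta\le0\quad\Longrightarrow\quad\omega^2d>3|\delta|. \tag{5}$$
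Suppose $d>0$, and evaluate at a minimum point of $U$. There $z'=1+\Lambda U$ is real. It is positive, because $z$ is injective and $\Omega$ contains the half-plane $\{y<-d\}$. Thus
$$-1<\Lambda U\le0,\qquad m=q(1+\Lambda U).$$

*Case $\omega>0$.* We compare with a laminar flow, as in [LWW]. Since $m>0$, we have $\omega U<c$ everywhere. So $cU-\omega U^2/2$ is also minimal at our point, and
$$0\ge\Lambda(cU-\omega U^2/2)=(c+\omega d)\Lambda U+\omega Q.$$
Hence $m\ge(c+\omega d)(1+\Lambda U)$, that is, $q\ge c+\omega d$. Squaring gives $\omega^2d\le-2\delta$, which contradicts (5).

*Case $\omega<0$.* Scale so that $c=1$ and $\omega=-1$. Then (5) gives $d-1>2+3g$, and $m>0$ gives $Q>d-1$. At the minimum $T\le0$, and Cauchy–Schwarz gives
$$4Q^2\le6|\Lambda U||T|\le6|T|.$$
So (4) yields
$$0>-(1+2gd)+g(d-1)+\tfrac23(d-1)^2+(1+g)d-\tfrac12d^2=\tfrac16(d-1)^2-\tfrac12-g .$$
The right side is positive, a contradiction.

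Thus $U\ge0$, and $\delta>0$ by (5). Scale so that $c=\omega=1$. Gravity becomes $\lambda=g/(c\omega)\in(0,1)$. Put
$$\varepsilon=1-\lambda,\qquad a=\max U.$$
Lemma 2 and the definition of a solitary wave give
$$3\varepsilon<a<\frac1{2\lambda}. \tag{6}$$
Also $a<1$, because $m>0$. So $\lambda>2/3$ and $6\lambda(1-\lambda)<1$. Hence $\lambda>(3+\sqrt3)/6=1/(3-\sqrt3)$. ∎

We keep this normalization through Section 7.

## 4. The maximum principle

Equation (4) can be written as
$$\frac1\pi\,\mathrm{p.v.}\!\int\frac{K(U(\alpha),U(s))}{(\alpha-s)^2}\,ds+\varepsilon U-\frac12U^2=0, \tag{7}$$
where
$$K(p,t)=(1-2\lambda p)(p-t)+\frac\lambda2(p-t)^2-\frac16(p-t)^3.$$
The key identity is
$$\begin{aligned}k(p,t):=-\partial_tK&=1-\lambda(p+t)-\tfrac12(p-t)^2\\&=1-2\lambda\max(p,t)+|p-t|\big(\lambda-\tfrac12|p-t|\big).\end{aligned} \tag{8}$$

Let $\mathcal S$ be the set of solutions of (7) in the open set
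$$\mathcal O=\Big\{(U,\lambda)\in H^2\times(\tfrac34,1):\ U\not\equiv0,\ -\tfrac12<U<\tfrac1{2\lambda}\Big\}.$$
By Proposition 3, $\mathcal S$ contains all solitary waves.

On $\mathcal O$, (8) gives $k>0$ on the range of $U$. So $K(p,t)$ has the sign of $p-t$, and (7) cannot hold at a nonpositive minimum of $U$. Thus $U>0$ on $\mathcal S$. By Lemma 2, (6) holds on $\mathcal S$, and so $\lambda>(3+\sqrt3)/6$ there.

**Lemma 4.** On bounded subsets of $C^{2/3}(\mathbb R)$, the functions $Q$ and $T$ are bounded in $C^{1/3}(\mathbb R)$, and they are continuous under locally uniform convergence of $U$. For solutions of (4) in such a set, every derivative of $U$ is uniformly bounded on $\{q\ge q_0\}$, for each $q_0>0$.

*Proof.* Write $s=\alpha+t$ in the integrals. When $\alpha$ changes by $b$, the numerators change by at most $C|t|^{2/3}\min(|t|,|b|)^{2/3}$. Integrating against $t^{-2}dt$ gives $C|b|^{1/3}$. Continuity follows by dominated convergence.

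By (4), $\Lambda U$ is then $C^{1/3}$ where $q>0$. The local Schauder estimate for $\Lambda$ gives $U\in C^{4/3}$ there.

Suppose $U\in C^r$ on an interval, with $r>1$ not an integer. Differentiation under the integral for small $t$ shows that $Q,T\in C^{r'}_{\rm loc}$ for all $r'<r$. The part of the integral away from $t=0$ is a polynomial in $U(\alpha)$ with smooth coefficients. Hence $U\in C_{\rm loc}^{r'+1}$, and we iterate. ∎

**Lemma 5.** If $(U,\lambda)\in\mathcal S$, then after a translation $U$ is even and $U'<0$ on $(0,\infty)$.

*Proof.* We use the direct method of moving planes [CLL]. For $\sigma\in\mathbb R$ put
$$f(\alpha)=U(2\sigma-\alpha)-U(\alpha),\qquad S(\alpha)=\tfrac12\big(U(2\sigma-\alpha)+U(\alpha)\big).$$
Subtracting the equations for $U$ and its reflection gives
$$\frac1\pi\,\mathrm{p.v.}\!\int_\sigma^\infty\Big[\frac{\Phi(f(\alpha)-f(s))}{(\alpha-s)^2}+\frac{\Phi(f(\alpha)+f(s))}{(\alpha+s-2\sigma)^2}\Big]ds+(\varepsilon-S-2\lambda\Lambda S)f(\alpha)=0, \tag{9}$$
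where $\Phi(e)=k(S(\alpha),S(s))\,e-e^3/24$.

Let $V=\frac1{2\lambda}-S$. Then $f^2\le4SV$, so
$$\lambda V-\tfrac12V^2-\tfrac18f^2\ge V\big(\lambda-\tfrac1{4\lambda}\big).$$
Also $k(S(\alpha),S(s))=\lambda(V(\alpha)+V(s))-\frac12(V(\alpha)-V(s))^2$. Hence
$$k(S(\alpha),S(s))\ge c_0+\tfrac18\big(f(\alpha)^2+f(s)^2\big),$$
with $c_0>0$ independent of $\sigma$. Both values of $\Phi$ in (9) therefore have the sign of their arguments. Their sum is
$$2f(\alpha)\big[k-\tfrac1{24}f(\alpha)^2-\tfrac18f(s)^2\big],$$
and this bracket is at least $c_0$.

Suppose $f|_{(\sigma,\infty)}$ has a negative minimum at $\alpha$. The first numerator in (9) is nonpositive, so replacing its denominator by the second denominator increases the integral. Dividing by $f(\alpha)<0$, we obtain
$$\frac{2c_0}{\pi(\alpha-\sigma)}+\varepsilon-S(\alpha)-2\lambda\Lambda S(\alpha)\le0. \tag{10}$$
Hence $\alpha-\sigma\ge r_1$, for some $r_1>0$ independent of $\sigma$.

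Also $|\alpha|\le R$, with $R$ independent of $\sigma$. Indeed, if $|\alpha|$ is large, then $0<U(2\sigma-\alpha)<U(\alpha)$ forces $|2\sigma-\alpha|$ to be large. Then $S(\alpha)$ and $\Lambda S(\alpha)$ are small, contradicting (10).

So $f\ge0$ on $(\sigma,\infty)$ whenever $\sigma\ge R$. Let $[\sigma_*,\infty)$ be the largest interval of such $\sigma$. Then $U'\le0$ on this interval, so $\sigma_*$ is finite. Negative minima for a sequence $\sigma_n\uparrow\sigma_*$ accumulate at a point $\alpha>\sigma_*$ where $f(\alpha)=0$. At that point the integrand in (9) is nonpositive, and it is negative wherever $f(s)>0$. So $f\equiv0$. We translate $\sigma_*$ to $0$.

Finally, suppose $U'(\alpha)=0$ at some $\alpha>0$. Differentiating (7) gives
$$\int_0^\infty k(U(\alpha),U(s))\,|U'(s)|\Big[\frac1{(\alpha-s)^2}-\frac1{(\alpha+s)^2}\Big]ds=0, \tag{11}$$
which is impossible. ∎

From now on, $\mathcal O$ and $\mathcal S$ are restricted to even functions. On $\mathbb R$ write $z'=|z'|e^{-i\vartheta}$.

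**Lemma 6.** Every element of $\mathcal S$ is a solitary wave with $\operatorname{Re}z'>0$ and $\psi_y<0$. Moreover, $q\cos\vartheta$ increases on $(0,\infty)$.

*Proof.* By Lemma 5, $\operatorname{Im}z'\neq0$ off the imaginary axis. On that axis,
$$z'(-ib)=1+\frac2\pi\int_0^\infty\frac{t\,|U'(t)|}{t^2+b^2}\,dt>0. \tag{12}$$
So $(x,y)$ are local coordinates on $\overline{\mathbb C_-}$. Define $\psi$ there from the Poisson extension $h$. By Lemma 1, $m=q|z'|>0$. Thus $\nabla\psi=-qn$ on the boundary, where $n=(\sin\vartheta,\cos\vartheta)$.

We use the pressure, as in [V2, CSV2]. Put
$$w=-\psi_y,\qquad P=\tfrac12(1-|\nabla\psi|^2)-\lambda y+\psi .$$
The function $w$ is harmonic. Since $h$ and $\nabla h$ vanish at infinity, $\liminf w\ge1$ and $\liminf P\ge0$ there. On the boundary, with $\partial_s$ the arclength derivative,
$$P=0,\qquad w=q\cos\vartheta,\qquad P_x=-q\,\partial_sw,\qquad P_y=-q\,\partial_nw-w-\lambda. \tag{13}$$

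The matrix $M=I-D^2\psi$ has trace one. It satisfies $M\nabla\psi=\nabla P+\lambda e_y$ and $\Delta P=2\det M$. By Cayley–Hamilton,
$$|\nabla\psi|^2\Delta P+2(\nabla P+2\lambda e_y-\nabla\psi)\cdot\nabla P=-2\lambda(w+\lambda).$$
If $w>-\lambda$ everywhere, then $P$ has no interior minimum, so $P>0$ inside. Hopf's lemma then gives
$$w>-\lambda\ \text{ everywhere}\quad\Longrightarrow\quad\partial_nP<0\ \text{ on the boundary}. \tag{14}$$

Suppose $\inf w\le0$. The infimum is attained at a boundary point other than the crest. There $\partial_sw=0$, $\partial_nw<0$ and $\sin\vartheta\ne0$. Since $\nabla P$ is parallel to $n$ and $P_x=0$, we get $\nabla P=0$. Then (13) gives $\inf w>-\lambda$, and (14) contradicts $\nabla P=0$.

So $w>0$. Hence $\operatorname{Re}z'>0$ on $\mathbb R$, and therefore on $\overline{\mathbb C_-}$. This makes $z$ injective. Finally, (13) and (14) give $\partial_sw>0$ for $\alpha>0$. ∎

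## 5. Compactness and the global curve

On $\mathcal S$ we have $0<m\le1$ and
$$(q^3)'=3\lambda m\sin\vartheta. \tag{15}$$
So $q^3$ is $3$-Lipschitz, and $\mathcal S$ is bounded in $C^{2/3}(\mathbb R)$.

We will use another form of (4):
$$\Lambda(U-\lambda U^2)=\tfrac12U^2-\varepsilon U+(\lambda Q+T). \tag{16}$$
By (2), $\lambda Q+T\ge0$.

We also use a Liouville property: *if $f$ and $F$ are bounded and continuous and $\Lambda f=F\ge0$ weakly, then $F=0$.* To see this, test with
$$\varphi_n=\frac1{\log n^2}\log\frac{n^2+\alpha^2}{1+\alpha^2}.$$
These functions are nonnegative, tend to $1$ pointwise, and satisfy $\|\Lambda\varphi_n\|_{L^1}\le2\pi/\log n$.

Let $\ell(\alpha)=(1+\alpha^2)^{-1}$, so that $\Lambda\ell=2\ell^2-\ell$. We quote two facts about the Benjamin–Ono soliton $\rho=4\ell$.

- Up to translation, $\rho$ is the only nonzero bounded smooth solution of $\Lambda u+u=u^2/2$ that vanishes at infinity [AT2].
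- The kernel of $\Lambda+1-\rho$ is spanned by $\rho'$ [BBSSB]. So this operator is invertible from even $H^2$ to even $H^1$.

The rescaled function $u=\varepsilon^{-1}U(\cdot/\varepsilon)$ solves
$$(1-2\lambda\varepsilon u)\Lambda u+u-\tfrac12u^2+\lambda\varepsilon Q(u)-\varepsilon^2T(u)=0. \tag{17}$$

**Proposition 7.** Every sequence $(U_n,\lambda_n)\in\mathcal S$ has a subsequence with $\lambda_n\to\lambda$ and $U_n\to U$ uniformly, such that one of the following holds:

- (i) $\lambda=1$, $U=0$, and $u_n\to\rho$ in $H^2$;
- (ii) $(U,\lambda)\in\mathcal S$, and $U_n\to U$ in $H^2$;
- (iii) $\lambda<1$, $2\lambda U(0)=1$, and $U\le C\ell$.

*Proof.* **Step 1: the limit decays.** Pass to a locally uniform limit $U$. It is even and nonincreasing on $(0,\infty)$, it solves (16) weakly, and $U(0)\ge3\varepsilon$. Translating to infinity shows that $U(\infty)\in\{0,2\varepsilon\}$.

If $U(\infty)=2\varepsilon$, the right side of (16) is nonnegative. By the Liouville property it is zero. Then $U\equiv2\varepsilon$, which forces $\varepsilon=0$.

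So either $\lambda=1$ and $U=0$, or $\lambda<1$, $U(0)>0$ and $U(\infty)=0$. In both cases monotonicity makes the convergence uniform.

**Step 2: the case $\lambda=1$.** Here $a_n\to0$. Combining (3) and (4) gives
$$q^2|z'-1|^2=2(U-\varepsilon)Q+Q^2-2T .$$
Let $L=\|U'\|_\infty$. Then $Q\le aL$. For $a\le1/4$, the identity gives $L^2/2\le3a^2L+a^2L^2$, so $L\le7a^2$.

The functions $a_n^{-1}U_n(\cdot/a_n)$ are therefore uniformly Lipschitz. A subsequence converges locally uniformly to a solution of
$$\Lambda v=\tfrac12v^2-\kappa v,\qquad v(0)=1,\qquad\kappa=\lim\varepsilon_n/a_n\le\tfrac13 .$$
As in Step 1, $v(\infty)\in\{0,2\kappa\}$, and $v(\infty)=2\kappa$ would force $v\equiv2\kappa<1$. So $\kappa>0$ and $v(\infty)=0$. The function $v$ is smooth by Schauder estimates, and [AT2] shows that $u_n\to\rho$ uniformly.

**Step 3: uniform tails.** In all cases, the $u_n$ are now bounded in $C^{2/3}$ and uniformly small at infinity. By (7), $u=u_n$ solves $\mathcal Lu+(1-u/2)u=0$, where
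$$\mathcal Lf(\xi)=\frac1\pi\,\mathrm{p.v.}\!\int b(\xi,\xi')\frac{f(\xi)-f(\xi')}{(\xi-\xi')^2}\,d\xi'.$$
Here $b$ is $K(p,t)/(p-t)$ evaluated at $p=\varepsilon u(\xi)$, $t=\varepsilon u(\xi')$. Thus $b>0$, $b(\xi,\xi)\le1$, and
$$|b(\xi,\xi')-b(\xi,\xi)|\le C\min(1,|\xi-\xi'|^{2/3}).$$
We have $|\Lambda\ell|\le\ell$ and
$$\int\min(1,|t|^{2/3})\,\frac{|\ell(\xi)-\ell(\xi+t)|}{t^2}\,dt\le C\ell(\xi).$$
By scaling, $\ell_R=\ell(\cdot/R)$ satisfies $|\mathcal L\ell_R|\le CR^{-1/3}\ell_R$ for $R\ge1$.

Choose $R$ so that $CR^{-1/3}\le1/2$ and $u\le1$ outside $[-R,R]$. Choose $N$ so that $u\le N\ell_R$ on $[-R,R]$. Both choices are uniform in $n$. At a positive maximum of $u-N\ell_R$ we would have
$$0\le\mathcal L(u-N\ell_R)\le-\tfrac12(u-N\ell_R)<0.$$
Hence $u_n\le C\ell$.

**Step 4: conclusion.** If $2\lambda U(0)=1$, we are in case (iii). Otherwise Lemma 4, whose proof also applies to (17), bounds all derivatives of $u_n$. Interpolation on unit intervals gives $|u_n'|+|u_n''|\le C\ell^{1/2}\in L^2$. So $u_n$ converges in $H^2$, which gives (i) or (ii). ∎

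**Proof of Theorem A.** Only the last assertion remains. Apply the implicit function theorem to (17) at $(\rho,0)$. For each small $\varepsilon>0$ it gives a unique even solution near $\rho$, and this solution is nondegenerate. By Proposition 7(i), there is $\varepsilon_0>0$ such that these are the only elements of $\mathcal S$ with $\varepsilon<\varepsilon_0$. ∎

Call this local curve $\mathcal C_0$. By uniqueness, it consists of the waves of [RW].

**Proof of Theorem B(1).** We use analytic global continuation: [BT, Theorem 9.1.1 and its proof], in the form of [CWW, Theorem 6.1] and [TWW, Theorem D.1].

> Let $\mathcal B$ be analytic on an open set $\mathcal O\subset X\times\mathbb R$, with $\mathcal B_U$ Fredholm of index zero at every zero. Suppose that closed bounded sets of zeros at positive distance from $\partial\mathcal O$ are compact. Let $\mathcal C_0$ be a curve of nondegenerate zeros issuing from a point of $\partial\mathcal O$. Then $\mathcal C_0$ extends to a continuous, locally injective curve of zeros, $0<\tau<\infty$, with local analytic parametrizations. The curve is nondegenerate except at a discrete set of $\tau$. It eventually leaves every compact subset of $\mathcal O$, and it stays off $\mathcal C_0$ for large $\tau$.

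Our $\mathcal B$ is a polynomial map from even $H^2$ to even $H^1$. Multiplication by an $H^1$ function is compact from $H^2$ to $H^1$. So is the commutator $[\Lambda,f]$ for $f\in H^2$, by approximation with $f\in C_c^\infty$. Modulo such operators, $\mathcal B_U=q^2(\Lambda+\varepsilon)$, which is invertible. This gives the Fredholm property.

By Proposition 7, the sets $\mathcal S\cap\{\varepsilon\ge\varepsilon_1,\ q(0)\ge q_0\}$ are compact for all $\varepsilon_1,q_0>0$. So the theorem applies, and by Lemma 6 the curve consists of solitary waves.

For large $\tau$ the curve is off $\mathcal C_0$, so $\varepsilon\ge\varepsilon_0$. Since it leaves every compact set, $q(0)\to0$. ∎

## 6. The corner: proof of Theorem B(2)

Let $(U_n,\lambda_n)\in\mathcal S$ with $q_n(0)\to0$. A subsequence has a limit $(U,\lambda)$ as in Proposition 7(iii). The convergence holds in $C^{1/2}\cap L^2$, so $W_n\to W$ uniformly. Also $m_n\to m=1-U-Q\in C^{1/3}$ locally uniformly.

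**Step 1: $m$ does not degenerate at the crest.** On $\mathcal S$ we have $\Lambda U(0)\ge0$. So (2) and (4) give
$$\big(\lambda-\tfrac a3\big)Q(0)\le a\big(\tfrac a2-\varepsilon\big).$$
Here $\lambda>0.78$, $a<0.64$, and $\frac a2-\varepsilon\le\frac1{4\lambda}+\lambda-1\le\frac14$. Hence $Q(0)<0.29$, and
$$m(0)=1-a-Q(0)\ge0.07 .$$
This bound passes to the limit.

**Step 2: the crest is the only singular point.** For a cutoff $\varphi\ge0$, Lemma 6 gives
$$\int\varphi\,\frac{m_n}{q_n}=\int\varphi|z_n'|\le\int\varphi\,(1+\Lambda U_n+|U_n'|)\le C .$$
By Step 1, $q$ cannot vanish on an interval around $0$. Since $q$ is monotone on $(0,\infty)$, it is positive for $\alpha\neq0$.

By Lemma 4, $U_n\to U$ smoothly on compact subsets of $\{\alpha\ne0\}$. So (3) and (7) hold there. The argument at (11) gives $U'<0$ on $(0,\infty)$. Thus $m=q|z'|>0$ for $\alpha\ne0$. Since $m(0)>0$ and $m(\infty)=1$, we conclude that $\inf m>0$.

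**Step 3: $q^3$ is comparable to $|\alpha|$ near $0$.** By (15), $q^3\le3|\alpha|$. So $V:=U(0)-U=q^2/2\lambda$ satisfies $V\le C|\alpha|^{2/3}$, and $|z'|\ge c_1|\alpha|^{-1/3}$ on $\mathbb R$.

In $\mathbb C_-$ we have $\operatorname{Re}z'>0$. So $\log z'$ has bounded imaginary part, and it is the Poisson integral of its boundary values. Hence $z'(-ib)\ge c_1b^{-1/3}$.

Split the integral in (12) at $t=Nb$, and integrate the tail by parts. This gives
$$c_1b^{-1/3}\le1+\frac{V(Nb)}b+C(Nb)^{-1/3}.$$
Fixing $N$ large, we get $V(\alpha)\ge c_2\alpha^{2/3}$ for small $\alpha>0$.

**Step 4: blow-up.** Taking harmonic conjugates gives $\vartheta=H\log m-H\log q$. Since $\log m$ is bounded, even and $C^{1/3}$, we have $H\log m=O(\alpha^{1/3})$.

Integrate the other term by parts and use (15). As $\alpha\downarrow0$,
$$\vartheta(\alpha)=\frac1{3\pi}\int_0^1\log\Big|\frac{\alpha+t}{\alpha-t}\Big|\,f(t)\,\frac{dt}t+o(1),\qquad f(t)=\frac{t\,m(t)\sin\vartheta(t)}{\int_0^tm\sin\vartheta}.$$
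By Step 3, $f$ is bounded on $(0,1)$. In the variable $\log\alpha$, the integral is the convolution of an $L^1$ function with a bounded one. So it is uniformly continuous.

Given $r_j\downarrow0$, a subsequence of $\vartheta(r_j\,\cdot)$ therefore converges locally uniformly on $(0,\infty)$. By dominated convergence, the limit satisfies
$$\vartheta_*(\alpha)=\frac1{3\pi}\int_0^\infty\log\Big|\frac{\alpha+t}{\alpha-t}\Big|\,\frac{\sin\vartheta_*(t)}{\int_0^t\sin\vartheta_*}\,dt,\qquad0\le\vartheta_*\le\frac\pi2. \tag{18}$$
Step 3 gives $c_3t\le\int_0^t\sin\vartheta_*\le t$. Restricting the integral in (18) to $\alpha<t<2\alpha/c_3$ then shows that $\inf\vartheta_*>0$.

The only solution of (18) with positive infimum is $\vartheta_*\equiv\pi/6$. This is due to Amick, Fraenkel and Toland [AFT] when $\vartheta_*\le\pi/3$, and to Varvaruca [V1] in the range needed here; see also [V2]. Hence $\vartheta(0+)=\pi/6$. By (15),
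$$q^2\sim A|\alpha|^{2/3}\quad\text{as }\alpha\to0,\ \text{ for some }A>0. \tag{19}$$

**Step 5: the limiting flow.** By Lemma 6, $q\cos\vartheta$ is nondecreasing on $(0,\infty)$. It is positive near $0$, so $\vartheta<\pi/2$ everywhere. Also $\vartheta\to0$ at infinity. The surface is therefore a Lipschitz graph with the stated properties, and $\eta_n\to\eta_*$ uniformly.

The holomorphic function $h_x-ih_y$ is bounded by $2$ for each $U_n$, by the maximum principle. So it is bounded in the limit. Its boundary values are continuous at the crest, because $q\to0$ there. Hence it is continuous at the crest, and $\nabla\psi\to0$. ∎

## 7. Morse index and non-uniqueness: proof of Theorem B(3)

The strategy is Plotnikov's [P2]. On $\mathcal S$, the operator $\mathcal B_U$ is self-adjoint with domain $H^1$. It is a bounded, relatively compact perturbation of $q\Lambda q+\varepsilon$. So its Morse index is finite, and is locally constant at nondegenerate points.

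The quartic part of $J$ is concave. Hence, for $\varphi$ in the span of the dilates of $\ell$,
$$\langle\mathcal B_U\varphi,\varphi\rangle\le\mathfrak a_U(\varphi):=\int q^2\big(\varphi\Lambda\varphi+\tfrac12\Lambda(\varphi^2)\big)+\int\varphi^2 .$$
The form $\mathfrak a_U(\varphi)$ is continuous under uniform convergence of $q^2$. For a highest wave, (19) and dominated convergence give
$$\lim_{r\to0}r^{-2/3}\mathfrak a_U(\varphi(\cdot/r))=A\,\mathfrak q(\varphi),\qquad \mathfrak q(\varphi):=\int|\alpha|^{2/3}\big(\varphi\Lambda\varphi+\tfrac12\Lambda(\varphi^2)\big).$$

Since $Q(\ell)=\ell/4$, beta integrals give
$$\mathfrak q(\ell)=\int|\alpha|^{2/3}\big(4\ell^3-2\ell^2-\tfrac14\ell\big)=\frac{7\pi}9-\frac{2\pi}3-\frac\pi2=-\frac{7\pi}{18}.$$
For $\ell_r=\ell(\cdot/r)$ we have $|\Lambda\ell_r|\le\ell_r/r$ and $\ell\,\ell_r=(\ell_r-r^2\ell)/(1-r^2)$. So the associated bilinear form satisfies $\mathfrak q(\ell,\ell_r)=O(r^{2/3})$.

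The matrix of $\mathfrak q$ on the functions $r^{-j/3}\ell_{r^j}$, $1\le j\le N$, therefore tends to $-\frac{7\pi}{18}I$ as $r\to0$. So at a highest wave, $\mathfrak a_U$ is negative definite on subspaces of every finite dimension. By parts (1) and (2), the Morse index tends to infinity along the curve.

There are thus isolated degenerate parameters $\tau_j\to\infty$ across which the index changes. Suppose that a neighbourhood of the wave at $\tau_j$ contains at most one solution for each $\lambda$. Since the curve is locally injective, $\lambda(\tau)$ is then strictly monotone near $\tau_j$.

Lyapunov–Schmidt reduction of $J$ gives a smooth family of functions on a ball in $\ker\mathcal B_U$. For $\lambda$ near $\lambda(\tau_j)$, each has exactly one critical point. This point is nondegenerate for $\lambda\ne\lambda(\tau_j)$, and its index differs from the Morse index by a constant.

The critical groups of a unique critical point are constant in such a family [Ch, Chapter I, §5]. So the indices on the two sides of $\tau_j$ agree, a contradiction. ∎

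## 8. Flat crests are impossible

This section is independent of the previous ones. Now $z=x+iy$ is the physical variable. We use the classical fact that a bounded harmonic function in a rectifiable Jordan domain is the integral of its nontangential limits against harmonic measure.

**Proof of Theorem C.** Suppose that $\eta(x)=o(x)$. Put
$$v=-\psi_x,\qquad f=-\psi_y-\gamma(0)y+iv .$$
Then $2\bar\partial f=i(\gamma(\psi)-\gamma(0))$. Almost everywhere on the right half of the surface,
$$f=qe^{i\vartheta}+O(q^2), \tag{20}$$
where $q=\sqrt{-2gy}$ and $\vartheta\in[0,\pi/2]$ is the downward inclination. We will show that $\arg f$ is small, and deduce that $|f|$ decays too slowly at the crest.

**Step 1: an upper bound.** Let $G$ be the Cauchy transform of $\mathbf 1_{\Omega_{r_0}}\bar\partial f$, minus its value at $0$. Then $G=O(|z|^{1/2})$.

For $t>0$, the function $(f-G)/(iz+t)^{1/2}$ is bounded and holomorphic. Since $\operatorname{Re}(iz)\ge0$, (20) bounds its boundary values independently of $t$. Letting $t\to0$ gives $|f|\le C|z|^{1/2}$. Integrating vertically from the surface, we obtain
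$$|f|\le C|z|^{1/2},\qquad|\psi|\le C|z|^{3/2},\qquad|\bar\partial f|\le C|z|^{3/2}. \tag{21}$$

**Step 2: a lower bound for $v$.** We have $\Delta v=-\gamma'(\psi)v$. So $v>0$ for $x>0$, and $v_x>0$ on the axis.

Use polar coordinates $(\varrho,\phi)$, with $\phi$ measured from the downward vertical. By flatness, the sector $0\le\phi\le4\pi/9$ lies in the fluid for small $\varrho$. For small $\varrho$, the function
$$\varrho^{9/4}(1+\varrho)\sin(9\phi/4)$$
is a subsolution of $\Delta-\|\gamma'\|_\infty$ in this sector, and it vanishes on the sides. Comparison gives
$$v_r:=v(r,-r)\ge c\,r^{9/4}\quad\text{for small }r. \tag{22}$$

**Step 3: the axis.** Let $E(r)=f(0,-r)$, which is real. By (21),
$$E(0+)=0,\qquad E'(r)=v_x(0,-r)+O(r^{3/2}).$$
In particular $E(r)\ge-Cr^{5/2}$.

The function $v$ is odd in $x$ and positive for $x>0$. Harnack's inequality up to the axis (the Carleson estimate) and interior gradient estimates give $|\nabla v|\le Cv_r/r$ on $[0,r]\times\{-r\}$. Using $f_x=v_y+iv_x$ and (22), we obtain
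$$|f(r,-r)-E(r)|+r|E'(r)|\le Cv_r. \tag{23}$$

**Step 4: the argument of $f$.** Fix a large $N$, and let $D=\Omega_{Nr}\cap\{x>0\}$. By (21), the Cauchy transform $G_r$ of $\mathbf 1_D\bar\partial f$ satisfies $|G_r|\le\mu:=C_Nr^{5/2}$.

Put $\sigma=r^{19/8}$, so that $\mu\ll\sigma\ll r^{9/4}$ as $r\to0$. Define
$$F=f-G_r+2i\mu+\sigma .$$
This function is holomorphic in $D$, and $\operatorname{Im}F\ge v+\mu>0$. So $\arg F\in(0,\pi)$ is a bounded harmonic function. We estimate its value at $(r,-r)$ from the three parts of $\partial D$.

- *The axis.* Here $\operatorname{Re}F\ge\sigma/2$ and $\operatorname{Im}F\le3\mu$. So $\arg F=o(1)$.
- *The circular arc.* Its harmonic measure is at most $C/N^2$, because $D$ lies in a quarter disc.
- *The surface.* Here $F=qe^{i\vartheta}+\sigma+O(q^2+\mu)$, and $|qe^{i\vartheta}+\sigma|\ge\max(q,\sigma)$. So $\arg F\le\vartheta+o(1)$ uniformly.

On the surface part, $\int\sin\vartheta\,ds\le|\eta(Nr)|=o(r)$. For each $\vartheta_0>0$, the set $\{\vartheta>\vartheta_0\}$ therefore has length $o(r)$.

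The harmonic measure of this set increases if we replace $D$ by the region below the graph of $x\mapsto\eta(\min(x_+,Nr))$. This graph is monotone, so it is a $1$-Lipschitz graph after rotation by $\pi/4$. Its distance from $(r,-r)$ is comparable to $r$. In such domains, harmonic measure is absolutely continuous with respect to arclength, with scale-invariant bounds [Da]. So the set has harmonic measure $o(1)$.

Altogether,
$$\limsup_{r\to0}\ \arg F(r,-r)\le C/N^2 .$$

**Step 5: contradiction.** At $(r,-r)$ we have $\operatorname{Im}F\ge v_r$. By (22) and (23), $|F|\le|E(r)|+Cv_r$ for small $r$, with $C$ independent of $N$. Since $N$ is arbitrary, Step 4 gives $v_r=o(|E(r)|)$.

By (23), $rE'(r)/E(r)\to0$. Hence $|E(r)|\ge c\,r^{1/4}$ for small $r$. This contradicts (21). ∎

**Proof of Corollary D.** Put the crest at the origin. A weak solution is Lipschitz and satisfies the boundary conditions of Theorem C [V2, §2]. By [V2, Theorem 5.2], $\eta(x)/|x|$ tends either to $-1/\sqrt3$ or to $0$. It remains to check the hypotheses on $v=-\psi_x$.

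Let $D$ be the half-period cell between the crest and the trough. The bounded function $v$ vanishes on the sides and the bed, and it has nonnegative nontangential limits on the surface. Since $\Delta v$ is bounded, $v$ is the sum of a nonnegative harmonic function and a Green potential that vanishes continuously on $\partial D$. So $\liminf v\ge0$ on $\partial D$.

The operator $\Delta+\gamma'(\psi)$ has the positive solution $-\psi_y$ on a strictly larger domain. Its principal eigenvalue on $D$ is therefore positive, and the maximum principle holds [BNV]. Thus $v\ge0$. Also $v\not\equiv0$, because $\eta$ is nonconstant. Theorem C now excludes the limit $0$. ∎

**Remark.** The hypothesis $\psi_x\le0$ cannot be dropped from the local Theorem C. Solve $\Delta\psi=1$ near the origin by Cauchy–Kovalevskaya, with $\psi=0$ and $\partial_n\psi=-\sqrt{2g}\,x^2$ on $y=-x^4$. The solution is even, has $\psi_y<0$ below the curve, and has a flat stagnant crest.
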